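\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\SQ}{\operatorname{SQ}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title[Vector-valued extensions and a problem of Kwapie\'n]{Vector-valued extensions of operators on $L^p$ and a problem of Kwapie\'n}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all $\ell^{r_1}(\cdots(\ell^{r_d}))$-valued inequalities which follow from finitely many scalar bounds $T\colon L^p\to L^q$ with $p\le q$. In particular, for $1<p<\infty$, the space $\ell^r(\ell^s)$ is isomorphic to a subspace of a quotient of an $L^p$-space if and only if $p\le r\le s\le 2$ or $2\le s\le r\le p$. This settles a problem going back to Kwapie\'n (1972). We also find the exact range of such inequalities for scalar Fourier multipliers, and we characterise the Banach spaces $Y$ for which $\ell^r(Y)$ is isomorphic to a subspace of a quotient of an $L^p$-space. The proofs use operators built from independent random variables indexed by a tree.
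\end{abstract}

\maketitle

\section{Introduction}

In \cite{MZ39} Marcinkiewicz and Zygmund proved that some vector-valued inequalities are automatic: if $p\in(1,\infty)$ and $r$ lies between $p$ and $2$, then \emph{every} bounded linear operator $T$ on $L^p$ satisfies
\begin{equation}\label{eq:MZ}
\Big\|\Big(\sum_k|Tf_k|^r\Big)^{1/r}\Big\|_{L^p}\le\|T\|\,\Big\|\Big(\sum_k|f_k|^r\Big)^{1/r}\Big\|_{L^p}.
\end{equation}
Kwapie\'n \cite{Kwa72} identified the Banach spaces $X$ which can replace $\ell^r$ here, up to a constant. They are the spaces isomorphic to a subspace of a quotient of an $L^p$-space, and for these we write $X\in\SQ_p$. The isometric version of this class consists of the $p$-spaces of Herz \cite{Her71}.

Kwapie\'n's theorem does not make it easy to decide whether a given space belongs to $\SQ_p$, and this has remained unknown even for $\ell^r(\ell^s)$. Amenta, Lorist, and Veraar \cite{ALV} met the question in multiplier theory. Their operator-valued Coifman--Rubio de Francia--Semmes theorems require the symbol to have $\ell^r(\ell^s)$-bounded range, and one would like to know when this holds for a single operator. They observed that every operator on $L^p$ is $\ell^r(\ell^s)$-bounded if $p\le r\le s\le2$ or $2\le s\le r\le p$. The problem of the remaining exponents is recorded as open in \cite[Section 3.2]{ALV}, where it is traced back to \cite[Problem 2]{Kwa72}. See \cite[Corollary 1.44]{DLOT} for a partial result, and \cite[Section 3.3]{ALV} for counterexamples involving families of operators and $r\in\{1,2,\infty\}$.

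We solve the problem for any number of exponents. For $\br=(r_1,\dots,r_d)$ let $\ell^{\br}:=\ell^{r_1}(\ell^{r_2}(\cdots(\ell^{r_d})))$. We call an operator \emph{$\ell^{\br}$-bounded} from $L^p$ to $L^q$ if its coordinatewise extension is bounded from $L^p(\ell^{\br})$ to $L^q(\ell^{\br})$.

\begin{thm}\label{thm:kwapien}
Let $p\in(1,\infty)$ and $\br\in[1,\infty)^d$. The following are equivalent:
\begin{enumerate}[(i)]
\item $\ell^{\br}\in\SQ_p$;
\item every bounded operator on $L^p(\RR)$ is $\ell^{\br}$-bounded;
\item every bounded scalar Fourier multiplier on $L^p(\RR)$ is $\ell^{\br}$-bounded;
\item the sequence $p,r_1,\dots,r_d,2$ is monotone.
\end{enumerate}
\end{thm}

The new part is the necessity of (iv). We also obtain the sharp rate of failure. For example, if $p\le s<r\le2$ or $2\le r<s\le p$, then the Banach--Mazur distance from $\ell^r_n(\ell^s_m)$ to the subspaces of quotients of $L^p$-spaces is comparable to $\min\{n,m\}^{|1/r-1/s|}$ (Corollary \ref{cor:distance}).

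For subspaces the role of the order of the exponents is classical: Kwapie\'n and Sch\"utt \cite{KS} showed that $\ell^r(\ell^s)$ does not embed into $L^1$ if $s<r\le2$. This does not decide the question for quotients of subspaces. Indeed, we show in Example \ref{ex:lattice} that for $p\in(1,2)$ the class $\SQ_p$ contains Banach lattices which do not embed into $L^1$.

An operator usually comes with more than one scalar bound, and then interpolation produces further vector-valued inequalities. Our main theorem says that there are no others. For $1<p\le q<\infty$ let $E_d(p,q)\subset[0,1]^{d+2}$ be the set of points
\[
\big(\tfrac1p,\tfrac1q,w_1,\dots,w_j,\tfrac12,\dots,\tfrac12\big),\qquad 0\le j\le d,\quad w_1,\dots,w_j\in\big[\tfrac1q,\tfrac1p\big].
\]
If $p=1$ or $q=\infty$, let $E_d(p,q):=\{(\frac1p,\frac1q)\}\times[0,1]^d$. These points describe the estimates given by Minkowski's inequality and the Hilbert space case of the Marcinkiewicz--Zygmund theorem.

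\begin{thm}\label{thm:main}
Let $K$ be a non-empty finite set of pairs $(p_i,q_i)$ with $1\le p_i\le q_i\le\infty$, and let $C_d(K)$ be the convex hull of $\bigcup_iE_d(p_i,q_i)$. For $p,q,r_1,\dots,r_d\in[1,\infty]$ the following are equivalent:
\begin{enumerate}[(i)]
\item every operator which is bounded from $L^{p_i}(\RR)$ to $L^{q_i}(\RR)$ for all $i$ is $\ell^{\br}$-bounded from $L^p(\RR)$ to $L^q(\RR)$;
\item $\big(\frac1p,\frac1q,\frac1{r_1},\dots,\frac1{r_d}\big)\in C_d(K)$.
\end{enumerate}
\end{thm}

This is deduced from Theorem \ref{thm:quant}, which gives the order of growth of the best constants outside $C_d(K)$.

For Fourier multipliers the answer is expressed by the variation of the sequence of reciprocal exponents,
\[
V(p,\br):=\Big|\frac1p-\frac1{r_1}\Big|+\Big|\frac1{r_1}-\frac1{r_2}\Big|+\dots+\Big|\frac1{r_d}-\frac12\Big|.
\]
Let $M^q$ be the space of symbols $m\colon\RR\to\CC$ for which the multiplier $T_m$ is bounded on $L^q(\RR)$. Recall that $M^q=M^{q'}$.

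\begin{thm}\label{thm:mult}
Let $q\in(1,2]$ and $p,r_1,\dots,r_d\in[1,\infty)$.
\begin{enumerate}[(i)]
\item $T_m$ is $\ell^{\br}$-bounded on $L^p(\RR)$ for all $m\in M^q$ if and only if $V(p,\br)\le\frac1q-\frac12$.
\item $T_m$ is $\ell^{\br}$-bounded on $L^p(\RR)$ for all $m\in\bigcap_{1<t<\infty}M^t$ if and only if $V(p,\br)<\frac12$.
\end{enumerate}
If $q<2$, there is a single $m\in M^q$ for which $\ell^{\br}$-boundedness on $L^p(\RR)$ fails for all $d$, $p$, and $\br$ with $V(p,\br)>\frac1q-\frac12$.
\end{thm}

For instance, a multiplier which is bounded on $L^t$ for all $t\in(1,\infty)$ is always $\ell^3(\ell^4)$-bounded on $L^4$, but it need not be $\ell^3(\ell^4(\ell^3(\ell^4)))$-bounded there. Multipliers on spaces with two exponents were studied by Herz and Rivi\`ere \cite{HR72} and McCarthy \cite{McC74}, and we claim no novelty for $d=1$.

Finally, the inner space in Theorem \ref{thm:kwapien} may be an arbitrary Banach space.

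\begin{thm}\label{thm:sums}
Let $p\in(1,\infty)$, $r\in[1,\infty)$, and let $Y$ be a Banach space. Then $\ell^r(Y)\in\SQ_p$ if and only if every operator which is bounded on both $L^p(\RR)$ and $L^2(\RR)$ extends boundedly to $L^r(\RR;Y)$. In particular, $\ell^2(Y)\in\SQ_p$ if and only if $Y$ is isomorphic to a Hilbert space.
\end{thm}

The constructions draw on several earlier ideas. The scalar estimates rest on Rosenthal's inequality \cite{Ros70}. Lemma \ref{lem:tree} is a finite-depth relative of the complemented tree subspaces of Bourgain, Rosenthal, and Schechtman \cite{BRS81}. Selecting one entry at random from each row of a matrix is the device behind the Kwapie\'n--Sch\"utt inequality \cite{KS}; a reverse form in $L^p$, $p\ge2$, is derived from Rosenthal's inequality in \cite{Rev26}. Qiu \cite{Qiu12} used independent copies to make lower bounds multiply under iteration of mixed norms. The additional point here is that the vector-valued norms of our operators multiply over the levels of a tree, whereas their scalar norms are controlled by a maximum over the levels.

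\subsection*{Overview}
\begin{itemize}
\item Section \ref{sec:prel} contains the positive estimates and the tree form of Rosenthal's inequality.
\item Section \ref{sec:sums} proves Theorem \ref{thm:sums}, which already answers Kwapie\'n's question, and gives two non-examples.
\item Section \ref{sec:general} proves Theorem \ref{thm:main} in quantitative form.
\item Section \ref{sec:mult} treats Fourier multipliers and completes the proof of Theorem \ref{thm:kwapien}.
\end{itemize}

\subsection*{Notation}
Scalars are complex and Banach spaces are non-zero. For $\bn\in\NN^d$ we put $\ell^{\br}_{\bn}:=\ell^{r_1}_{n_1}(\cdots(\ell^{r_d}_{n_d}))$. A \emph{finite space} is a finite set in which every point has finite positive measure. Subscripts on $\lesssim$ and $\simeq$ list the parameters on which the implicit constants depend. We refer to \cite{BL76} for the complex interpolation spaces $[X_0,X_1]_\theta$ and for interpolation of Bochner spaces.

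\section{Preliminaries}\label{sec:prel}

\subsection{Vector-valued extensions}
By an \emph{operator} we mean a linear map $T$ from the integrable simple functions on a $\sigma$-finite measure space $S$ to the measurable functions on a $\sigma$-finite measure space $S'$. For a Banach space $X$ we denote $T\otimes I_X$ again by $T$. Let $\|T\|_{p,q;X}\in[0,\infty]$ be the least $C$ such that
\[
\|Tf\|_{L^q(S';X)}\le C\|f\|_{L^p(S;X)}
\]
for all integrable simple $f\colon S\to X$. We omit $X$ if $X=\CC$, and we omit $q$ if $q=p$. For a finite set $K$ of pairs of exponents, put $\|T\|_K:=\max_{(p,q)\in K}\|T\|_{p,q}$. Finally, set
\[
\kappa_p(X):=\sup\{\|T\|_{p;X}:\|T\|_p\le1\}.
\]

\begin{thm}[Kwapie\'n \cite{Kwa72}; see also \cite{Pis10}]\label{thm:Kw}
Let $p\in(1,\infty)$. Then $\kappa_p(X)$ is the infimum of the Banach--Mazur distances from $X$ to subspaces of quotients of $L^p$-spaces. In particular, $X\in\SQ_p$ if and only if $\kappa_p(X)<\infty$.
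\end{thm}

We will use the following standard reduction.

\begin{lem}\label{lem:reduction}
The supremum of $\|T\|_{p,q;X}$ over all $T$ with $\|T\|_K\le1$ is unchanged if only operators between finite spaces are allowed. If it is infinite, then there is an operator with $S=S'=\RR$, $\|T\|_K\le1$, and $\|T\|_{p,q;X}=\infty$.
\end{lem}

\begin{proof}
Given $T$ and a simple function $f$, restrict $T$ to the span of the indicators of the non-zero level sets of $f$. Compose it with averaging operators $A_j$ over finite families of disjoint sets, chosen so that $A_jTf\to Tf$ almost everywhere. This does not increase $\|T\|_K$, and Fatou's lemma gives the first assertion.

For the second, choose $T_j$ between finite spaces with $\|T_j\|_K\le2^{-j}$ and $\|T_j\|_{p,q;X}\ge j$. Identify the points of all these spaces with disjoint intervals of the corresponding lengths. Precompose $T_j$ with averaging over the intervals in its domain, and sum over $j$.
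\end{proof}

\subsection{Elementary estimates}
For $z=(\frac1p,\frac1q,\frac1{r_1},\dots,\frac1{r_d})\in[0,1]^{d+2}$ write
\[
[T]_z^{\bn}:=\|T\|_{p,q;\ell^{\br}_{\bn}},\qquad [T]_z:=\sup_{\bn}\,[T]_z^{\bn}=\|T\|_{p,q;\ell^{\br}}.
\]
The Riesz--Thorin theorem for mixed norms \cite{BP61} states that these quantities are logarithmically convex functions of $z$.

\begin{lem}\label{lem:positive}
If $K$ is as in Theorem \ref{thm:main} and $z\in C_d(K)$, then $[T]_z\le\|T\|_K$.
\end{lem}

\begin{proof}
By convexity it suffices to show that $[T]_z\le\|T\|_{p,q}$ for $z\in E_d(p,q)$. If $p=1$ or $q=\infty$, then $\|T\|_{p,q;X}\le\|T\|_{p,q}$ for all $X$, by the triangle inequality or by testing against functionals respectively. In general, for $p\le r\le q$ two applications of Minkowski's inequality give
\begin{equation}\label{eq:mink}
\|T\|_{p,q;L^r(X)}\le\|T\|_{p,q;X}.
\end{equation}
A Hilbert space $H$ embeds isometrically into $L^p$ by means of Gaussian variables, so \eqref{eq:mink} yields $\|T\|_{p,q;H}\le\|T\|_{p,q}$. Now apply \eqref{eq:mink} with $1/r=w_j,\dots,w_1$ in turn.
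\end{proof}

We will need $C_d(K)$ explicitly when $K$ consists of diagonal pairs. Describe a point $(\frac1p,\frac1p,\frac1{r_1},\dots,\frac1{r_d})$ by the affine coordinates
\begin{equation}\label{eq:delta}
\delta_k:=\frac1{r_k}-\frac1{r_{k+1}},\qquad 0\le k\le d,\quad r_0:=p,\quad r_{d+1}:=2.
\end{equation}
For $t\in(1,\infty)$ the set $E_d(t,t)$ then consists of the $d+1$ standard basis vectors multiplied by $\frac1t-\frac12$. Hence $C_d(\{(t,t)\})$ is the set of points for which $p=t$ and $p,r_1,\dots,r_d,2$ is monotone. Likewise, $C_d(\{(t,t),(t',t')\})$ is given by $V(p,\br)\le|\frac1t-\frac12|$.

\subsection{Rosenthal's inequality on a tree}\label{subs:tree}
Rosenthal's inequality \cite[Lemma 1]{Ros70} states that for $t\in[1,\infty)$ and independent non-negative random variables $\xi_i$,
\begin{equation}\label{eq:ros}
\EE\Big(\sum_i\xi_i\Big)^t\lesssim_t\Big(\sum_i\EE\xi_i\Big)^t+\sum_i\EE\xi_i^t.
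\end{equation}

Let $I_1,\dots,I_d$ be finite sets and $\Omega_1,\dots,\Omega_d$ finite probability spaces. The sets $B_j:=I_1\times\dots\times I_j$, with $B_0:=\{\emptyset\}$, are the levels of a tree. The letter $b$ will denote a leaf, that is, an element of $B_d$. We write $b|j:=(b_1,\dots,b_j)$, and $b\succeq a$ if $a$ is an initial segment of $b$.

For $1\le j\le d$ and $a\in B_{j-1}$ let $x_a$ be a random point of $\Omega_j$. For each leaf $b$ let $\eps_b$ be a random sign. We take all these variables to be the coordinates of a product probability space $\Omega$, and we put
\[
x(b):=(x_{b|0},\dots,x_{b|d-1})\in\Omega_1\times\dots\times\Omega_d.
\]
For a family $\phi=(\phi_b)_{b\in B_d}$ of functions on $\Omega_1\times\dots\times\Omega_d$ define
\[
U\phi:=\sum_b\eps_b\,\phi_b(x(b)).
\]
Then $U$ is an isometry from $\ell^2(B_d;L^2)$ into $L^2(\Omega)$, so $U^*U=I$. For $1\le j\le d$ set
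\[
\|\phi\|_{(j,p)}:=\bigg(\sum_{a\in B_{j-1}}\EE_{\le j}\Big(\sum_{b\succeq a}\EE_{>j}|\phi_b|^2\Big)^{p/2}\bigg)^{1/p},
\]
where $\EE_{\le j}$ and $\EE_{>j}$ denote integration in the first $j$ and the last $d-j$ variables.

\begin{lem}\label{lem:tree}
For $p\in[2,\infty)$ we have
\[
\|U\phi\|_{L^p}\lesssim_{p,d}\max_{1\le j\le d}\|\phi\|_{(j,p)}\qquad\text{and}\qquad\max_{1\le j\le d}\|U^*h\|_{(j,p)}\le\|h\|_{L^p}.
\]
\end{lem}

\begin{proof}
Let $\mathcal F_j$ be generated by the $x_a$ with $a\in B_0\cup\dots\cup B_{j-1}$. Put $W:=\sum_b|\phi_b(x(b))|^2$ and $W_j:=\EE(W|\mathcal F_j)$. Then $W_d=W$, and $W_j=\sum_{a\in B_{j-1}}H_a$ with
\[
H_a:=\sum_{b\succeq a}\big(\EE_{>j}|\phi_b|^2\big)(x_{a|0},\dots,x_{a|j-1}).
\]
Moreover $\|\phi\|_{(j,p)}^p=\sum_{a\in B_{j-1}}\EE H_a^{p/2}$.

Conditionally on $\mathcal F_{j-1}$, each $H_a$ with $a\in B_{j-1}$ is a function of $x_a$ alone. These variables are therefore conditionally independent, and \eqref{eq:ros} gives
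\[
\EE W_j^{p/2}\lesssim_p\EE W_{j-1}^{p/2}+\|\phi\|_{(j,p)}^p,\qquad 2\le j\le d.
\]
Also $\EE W_1^{p/2}=\|\phi\|_{(1,p)}^p$, and $\EE|U\phi|^p\lesssim_p\EE W^{p/2}$ by Khintchine's inequality. This proves the first estimate.

Since $p'\le2$, Jensen's inequality and the subadditivity of $u\mapsto u^{p'/2}$ give
\[
\EE|U\phi|^{p'}\le\EE W^{p'/2}\le\EE W_j^{p'/2}\le\|\phi\|_{(j,p')}^{p'}.
\]
The norm $\|\cdot\|_{(j,p')}$ is an $L^{p'}(L^2)$-norm with dual norm $\|\cdot\|_{(j,p)}$. The second estimate follows by duality.
\end{proof}

\section{\texorpdfstring{$\ell^r$}{lr}-sums of Banach spaces}\label{sec:sums}

\subsection{The characterisation}
For a Banach space $Y$ define
\[
\kappa_{p,2}^r(Y):=\sup\{\|T\|_{r;Y}:\|T\|_p\le1,\ \|T\|_2\le1\}.
\]
If this is finite, then $r$ lies between $p$ and $2$. To see this, note that the identity between one-point spaces of masses $1$ and $\lambda$ has $\|T\|_{t;Y}=\lambda^{1/t}$, and let $\lambda$ tend to $0$ and to $\infty$.

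\begin{thm}\label{thm:sums-quant}
For $p\in(1,\infty)$, $r\in[1,\infty)$, and every Banach space $Y$,
\[
\kappa_p(\ell^r(Y))\le\kappa^r_{p,2}(Y)\lesssim_p\kappa_p(\ell^r(Y)).
\]
\end{thm}

\begin{proof}
By Lemma \ref{lem:reduction} we need only consider operators between finite spaces.

\textbf{The second inequality.} Let $\|T\|_p,\|T\|_2\le1$. Multiplying the measures on $S$ and $S'$ by the same constant changes none of the norms $\|T\|_{t;Y}$. Neither does adding a point to each space and extending $T$ by zero. So we may assume that $S$ and $S'$ are probability spaces.

Apply Section \ref{subs:tree} with $d=2$, $I_1=\{1,\dots,n\}$, $|I_2|=|\Omega_1|=1$, and $\Omega_2=S$. Then $U\phi=\sum_{i=1}^n\eps_i\phi_i(x_i)$, where the $x_i$ are independent random points of $S$, and
\[
\|\phi\|_{(1,p)}=\Big(\sum_i\|\phi_i\|_{L^2}^2\Big)^{1/2},\qquad\|\phi\|_{(2,p)}=\Big(\sum_i\|\phi_i\|_{L^p}^p\Big)^{1/p}.
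\]
Define $U'$ and $x_i'$ in the same way from $S'$, and let
\[
T_n:=U'(T\oplus\dots\oplus T)U^*.
\]
The middle factor is contractive for both of the displayed norms. If $p\ge2$, Lemma \ref{lem:tree} therefore gives $\|T_n\|_p\lesssim_p1$. If $p<2$, the same bound follows by applying this argument to $T_n^*$ on $L^{p'}$.

Given $f\colon S\to Y$, let $F:=(\eps_if(x_i))_{i=1}^n$, a function with values in $\ell^r_n(Y)$. Then $T_nF=(\eps_i(Tf)(x_i'))_{i=1}^n$. By the law of large numbers and bounded convergence,
\[
n^{-1/r}\|F\|_{L^p(\ell^r_n(Y))}=\Big\|\Big(\frac1n\sum_{i=1}^n\|f(x_i)\|_Y^r\Big)^{1/r}\Big\|_{L^p}\longrightarrow\|f\|_{L^r(S;Y)}.
\]
The same holds for $T_nF$ and $Tf$. Hence $\|T\|_{r;Y}\lesssim_p\kappa_p(\ell^r(Y))$.

\textbf{The first inequality.} We use a change of density, in the manner of Maurey \cite{Mau74} and Johnson and Jones \cite{JJ78}. Suppose $\kappa:=\kappa^r_{p,2}(Y)<\infty$, so that $r$ lies between $p$ and $2$. It suffices to show that $\kappa_p(X)\le\kappa$ for $X=\ell^r_n(Y)$. For $p=2$ this is Fubini's theorem. By passing to adjoints and $Y^*$ if necessary, we may assume that $p>2$.

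Let $\|T\|_p\le1$, and let $v>0$ be a function on $S'$ with $\|v\|_{L^p}=1$. By H\"older's inequality and the $\ell^2$-case of \eqref{eq:MZ}, every finite family $(\phi_i)$ satisfies
\[
\int\sum_i|T\phi_i|^2v^{p-2}\le\Big\|\sum_i|\phi_i|^2\Big\|_{L^{p/2}}=\max_{\omega}\int\sum_i|\phi_i|^2\omega.
\]
Here $\omega$ ranges over the positive part of the unit ball of $L^{p/(p-2)}(S)$, which is compact and convex. By the minimax theorem one $\omega$ works for all families. Given $\eta>0$, we thus find $u>0$ with $\|u\|_{L^p}\le1+\eta$ and
\[
\int|T\phi|^2v^{p-2}\le\int|\phi|^2u^{p-2}\qquad\text{for all }\phi.
\]
Give $S$ and $S'$ the densities $u^p$ and $v^p$. The operator $\phi\mapsto v^{-1}T(u\phi)$ is then contractive on $L^2$ and on $L^p$. Its norm on $L^r(Y)$, and hence on $L^r(X)$, is at most $\kappa$. For $F\colon S\to X$ this gives
\[
\int\|TF\|_X^r\,v^{p-r}\le\kappa^r\int\|F\|_X^r\,u^{p-r}\le\kappa^r(1+\eta)^{p-r}\|F\|_{L^p(X)}^r.
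\]
Let $\eta\to0$ and take the supremum over $v$ to obtain $\|TF\|_{L^p(X)}\le\kappa\|F\|_{L^p(X)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sums}]
The first assertion follows from Theorems \ref{thm:Kw} and \ref{thm:sums-quant} and Lemma \ref{lem:reduction}. For the second it suffices, by Theorem \ref{thm:Kw}, to check that $\kappa^2_{p,2}(Y)=\kappa_2(Y)$ when $p\ne2$. Let $T$ act between finite spaces. Multiply the measure on $S'$ by $\lambda$ and $T$ by $\lambda^{-1/2}$. This preserves $\|T\|_2$ and $\|T\|_{2;Y}$. It multiplies $\|T\|_p$ by $\lambda^{1/p-1/2}$, which can be made arbitrarily small.
\end{proof}

\begin{cor}\label{cor:type}
Let $p\in(1,2]$ and $r\in[1,\infty)$. If $\ell^r(Y)\in\SQ_p$, then $p\le r\le2$ and $Y$ has type $r$.
\end{cor}

\begin{proof}
The operator $(a_k)\mapsto\sum_k\eps_ka_k$ is a contraction from $\ell^t$ to $L^t$ for $t\in\{p,2\}$. By Theorem \ref{thm:sums-quant} it is bounded from $\ell^r(Y)$ to $L^r(Y)$.
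\end{proof}

Since $\ell^s$ does not have type $r$ when $s<r$, this corollary and duality already solve Kwapie\'n's problem.

\subsection{Non-examples}
Kalton \cite{Kal85} proved that for $r\in[1,2)$, if $\ell^r(Y)$ embeds into $L^0$, then $Y$ embeds into $L^r$. One might therefore expect the condition in Theorem \ref{thm:sums} to be simply $Y\in\SQ_r$. This is not the case.

\begin{example}
Let $p\in(1,\infty)$ and let $r$ lie strictly between $p$ and $2$. There is a Banach space $Y\notin\SQ_r$ with $\kappa_p(\ell^r(Y))=1$.
\end{example}

\begin{proof}
By duality assume $2<r<p$, and write $\frac1r=\frac{1-\theta}2+\frac\theta p$. Constants below depend only on $p$ and $r$, and $|\cdot|$ is the Euclidean norm. By \cite{FLM77}, for each $n$ there are $N\lesssim n^{r/2}$ and $v_1,\dots,v_N\in\RR^n$ such that $(\sum_j|a\cdot v_j|^r)^{1/r}\simeq|a|$ for all $a\in\RR^n$, and hence for all $a\in\CC^n$. Thus $|v_j|\lesssim1$. Averaging over a random sign vector $a=\eps$ gives $\sum_j|v_j|^r\gtrsim n^{r/2}$.

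Let $Z_n$ be $\CC^n$ with the norm $(\sum_j|a\cdot v_j|^p)^{1/p}$, let $Y_n:=[\ell^2_n,Z_n]_\theta$, and let $Y$ be the $\ell^r$-sum of the $Y_n$. Since $Z_n$ is a subspace of $\ell^p$, interpolation and Fubini's theorem give $\kappa^r_{p,2}(Y)\le1$. So $\kappa_p(\ell^r(Y))=1$ by Theorem \ref{thm:sums-quant}.

The operator $Tf:=(\EE(f\,\eps\cdot v_j))_{j=1}^N$ from $L^r(\{-1,1\}^n)$ to $\ell^r_N$ has norm $\lesssim1$ by Bessel's inequality. It maps the $Y_n$-valued function $\eps$ to $(v_j)_j$. By Khintchine's inequality,
\[
\|\eps\|_{L^r(Y_n)}\le n^{(1-\theta)/2}\|\eps\|_{L^p(Z_n)}^\theta\lesssim n^{(1-\theta)/2}N^{\theta/p}.
\]
The functional $a\mapsto a\cdot v_j$ has norm $\lesssim1$ on $\ell^2_n$ and on $Z_n$, hence on $Y_n$. Therefore $\|v_j\|_{Y_n}\gtrsim|v_j|^2$, and
\[
\sum_j\|v_j\|_{Y_n}^r\gtrsim\frac1N\Big(\sum_j|v_j|^r\Big)^2\gtrsim n^{r/2}.
\]
It follows that $\kappa_r(Y_n)\gtrsim n^{\theta(1-r/p)/2}$, which is unbounded.
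\end{proof}

The next example shows that, even for Banach lattices, membership of $\SQ_p$ cannot be reduced to embeddability.

\begin{example}\label{ex:lattice}
Let $p\in(1,2)$. There is a Banach space $X$ with a $1$-unconditional basis such that $\kappa_p(X)=1$ and $X$ does not embed isomorphically into $L^1$.
\end{example}

\begin{proof}
For $n$ a power of $2$, let $X_n:=[\ell^p_i(\ell^2_j),\ell^p_j(\ell^2_i)]_{1/2}$, a space of $n\times n$ matrices with row index $i$ and column index $j$. Let $X$ be the $\ell^p$-sum of the $X_n$. By Lemma \ref{lem:positive} and interpolation, $\kappa_p(X)=1$. With $\beta:=\frac1{2p}+\frac14<\frac1p$, interpolation also gives
\begin{equation}\label{eq:sets}
\|\ind_{A\times B}\|_{X_n}\le(|A||B|)^\beta,\qquad\|\ind_{\Gamma_\pi}\|_{X_n}\ge n^{1/p},
\end{equation}
where $\Gamma_\pi$ is the graph of a permutation $\pi$. For the second estimate, note that summation over $\Gamma_\pi$ has norm $n^{1/p'}$ on both endpoint spaces.

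For $k\in\{1,2,4,\dots,n\}$ let $A_k$ and $B_k$ be random subsets of $\{1,\dots,n\}$ containing each point with probability $k/n$ and $1/k$ respectively. Let $\pi$ be a uniform random permutation. All these choices are independent. We claim that every scalar matrix $u$ satisfies
\begin{equation}\label{eq:claim}
\EE\|u\ind_{\Gamma_\pi}\|_{\ell^2}\le4\sum_k\EE\|u\ind_{A_k\times B_k}\|_{\ell^2}.
\end{equation}
Rank the entries of each row by decreasing modulus. Let $v_{i,k}$ be the modulus of the entry of rank $k$ in row $i$, and put $\psi_k(A):=(\sum_{i\in A}v_{i,k}^2)^{1/2}$. Let $R_k$ be the set of rows $i$ in which $u_{i\pi(i)}$ has rank in $[k,2k)$. The left side of \eqref{eq:claim} is at most $\sum_k\EE\psi_k(R_k)$.

Fix $k$ and put $D_i:=\psi_k(A_k\cup\{i\})-\psi_k(A_k\setminus\{i\})$. Concavity of the square root gives
\[
\psi_k(R_k)\le\psi_k(A_k)+\sum_{i\in R_k}D_i,\qquad\sum_{i\in A_k}D_i\le\psi_k(A_k).
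\]
The variable $D_i$ is independent of the events $\{i\in R_k\}$ and $\{i\in A_k\}$, and the first event is no more likely than the second. Hence $\EE\psi_k(R_k)\le2\EE\psi_k(A_k)$. Finally, $B_k$ meets the $k$ highest-ranked positions of any given row with probability at least $1/2$. By Minkowski's inequality, $\EE\psi_k(A_k)\le2\EE\|u\ind_{A_k\times B_k}\|_{\ell^2}$. This proves \eqref{eq:claim}.

Suppose that $u_{ij}\in L^1$ satisfy $\|x\|_{X_n}\le\|\sum x_{ij}u_{ij}\|_{L^1}\le D\|x\|_{X_n}$ for all $x$. By unconditionality and Khintchine's inequality,
\[
\|\ind_\Gamma\|_{X_n}\le\int\|u\ind_\Gamma\|_{\ell^2}\lesssim D\|\ind_\Gamma\|_{X_n}
\]
for every set $\Gamma$. Integrate \eqref{eq:claim} and use \eqref{eq:sets}, Jensen's inequality, and $\EE|A_k||B_k|=n$. We obtain $n^{1/p}\lesssim Dn^\beta\log(2n)$, so $D$ cannot be bounded independently of $n$.
\end{proof}

\section{\texorpdfstring{$\ell^{\br}$}{lr}-boundedness of general operators}\label{sec:general}

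\subsection{The sharp estimate}
The following is the quantitative form of Theorem \ref{thm:main}.

\begin{thm}\label{thm:quant}
Let $K$ be as in Theorem \ref{thm:main}, let $z=(\frac1p,\frac1q,\frac1{r_1},\dots,\frac1{r_d})\in[0,1]^{d+2}$, and let $\bn\in\NN^d$. Put
\[
D:=\inf\Big\{\prod_{k=1}^dn_k^{|1/r_k-w_k|}:\big(\tfrac1p,\tfrac1q,w_1,\dots,w_d\big)\in C_d(K)\Big\},
\]
with $\inf\emptyset=\infty$. Then
\[
D\lesssim_{K,d}\sup\{[T]_z^{\bn}:\|T\|_K\le1\}\le D.
\]
\end{thm}

The lower bound comes from the next proposition, which realises every linear functional of the exponents by an operator.

\begin{prop}\label{prop:game}
Let $\Lambda(u,v,w):=\lambda u+\mu v+\sum_{k=1}^d\nu_kw_k$, where $\lambda,\mu,\nu_k\in\RR$ and $|\nu_k|\le\log n_k$. There is an operator $T$ between finite spaces such that
\begin{align*}
[T]_z^{\bn}&\ge2^{-d}e^{\Lambda(z)},&&z\in[0,1]^{d+2},\\
\|T\|_{p,q}&\lesssim_{p,q,d}\max_{\zeta\in E_d(p,q)}e^{\Lambda(\zeta)},&&1\le p\le q\le\infty.
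\end{align*}
\end{prop}

The operator is best pictured in terms of a game on a tree. One player moves at the levels where $\nu_k\ge0$, and the other moves at the remaining levels. The operator sends the indicator of the first player's strategies which allow a given play to the corresponding indicator for the second player.

\begin{proof}
Let $m_k:=\lfloor e^{|\nu_k|}\rfloor\le n_k$, $P:=\{k:\nu_k\ge0\}$, and $Q:=\{k:\nu_k<0\}$. For $w\in[0,1]^d$ put
\[
R(w):=\prod_{k\in P}m_k^{w_k-1/2}\prod_{k\in Q}m_k^{1/2-w_k}.
\]
We will construct an operator $T$ on a finite probability space such that
\begin{equation}\label{eq:goal}
[T]^{\bn}_{(u,v,w)}\ge R(w),\qquad\|T\|_{p,q}\lesssim_{p,q,d}\max\big\{R(w):(\tfrac1p,\tfrac1q,w)\in E_d(p,q)\big\}.
\end{equation}
This suffices. Indeed, multiply the measure on the domain by $e^{-\lambda}$, the measure on the target by $e^\mu$, and $T$ by $1/R(0)$. Then $R(w)$ is replaced by $e^{\lambda u+\mu v}R(w)/R(0)$, which is within a factor $2^d$ of $e^{\Lambda(u,v,w)}$.

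\textbf{Step 1: The operator.} Use the notation of Section \ref{subs:tree} with $I_k=\Omega_k=\{1,\dots,m_k\}$ and uniform probabilities. For $A\in\{P,Q\}$, $0\le j\le d$, and $c\in B_j$ put
\[
M^A_j:=\prod_{k\in A,\,k\le j}m_k,\qquad G^A_c:=\{x_{c|k-1}=c_k\text{ for all }k\in A\text{ with }k\le j\}.
\]
The event $G_c^A$ has probability $1/M_j^A$. Hence the functions
\[
f^A_b:=(M^A_d)^{1/2}\,\eps_b\ind_{G^A_b},\qquad b\in B_d,
\]
are orthonormal. Define $U_A\alpha:=\sum_b\alpha_bf^A_b$ for $\alpha\in\ell^2(B_d)$, and let
\[
T:=U_QU_P^*.
\]

Then $Tf^P_b=f^Q_b$ for all $b$. At any point of $\Omega$, the leaves $b$ with $f^A_b\ne0$ are those of a subtree which has one branch at each step $k\in A$ and $m_k$ branches at each step $k\notin A$. With $w_k=1/r_k$ we therefore have, at every point,
\[
\|(f^A_b)_b\|_{\ell^{\br}}=(M^A_d)^{1/2}\prod_{k\notin A}m_k^{w_k}.
\]
The ratio of these constants for $A=Q$ and $A=P$ is $R(w)$. This proves the first part of \eqref{eq:goal}.

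\textbf{Step 2: Estimates for $U_A$.} For $0\le j\le d$ let
\[
N_{j,t}(\alpha):=\bigg(\sum_{c\in B_j}\Big(\sum_{b\succeq c}|\alpha_b|^2\Big)^{t/2}\bigg)^{1/t}.
\]
We claim that for $t\in[2,\infty)$,
\begin{align}
\|U_A\alpha\|_{L^t}&\lesssim_{t,d}\max_{0\le j\le d}(M^A_j)^{1/2-1/t}N_{j,t}(\alpha),\label{eq:U}\\
N_{j,t}(U_A^*h)&\le(M^A_j)^{1/t-1/2}\|h\|_{L^t},\qquad0\le j\le d.\label{eq:Ustar}
\end{align}
We have $U_A\alpha=U\phi$ with $\phi_b(y)=\alpha_b\prod_{k\in A}m_k^{1/2}\ind_{\{y_k=b_k\}}$, and
\[
\EE_{>j}|\phi_b|^2=|\alpha_b|^2M^A_j\prod_{k\in A,\,k\le j}\ind_{\{y_k=b_k\}}.
\]
Fix $a\in B_{j-1}$ and consider the leaves $b\succeq a$. If $j\in A$, the last product has disjoint supports for different values of $b_j$. If $j\notin A$, it is the same for all these leaves. Consequently
\[
\|\phi\|_{(j,t)}=\begin{cases}(M^A_j)^{1/2-1/t}N_{j,t}(\alpha),&j\in A,\\(M^A_{j-1})^{1/2-1/t}N_{j-1,t}(\alpha),&j\notin A,\end{cases}
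\]
and \eqref{eq:U} follows from Lemma \ref{lem:tree}.

For $c\in B_j$ the function $\sum_{b\succeq c}|\alpha_bf^A_b|^2$ is supported on $G^A_c$ and has mean $\sum_{b\succeq c}|\alpha_b|^2$. Since $t'\le2$, averaging over the signs and using H\"older's inequality gives
\[
\EE|U_A\alpha|^{t'}\le\sum_{c\in B_j}\EE\Big(\sum_{b\succeq c}|\alpha_bf_b^A|^2\Big)^{t'/2}\le(M^A_j)^{t'/2-1}N_{j,t'}(\alpha)^{t'}.
\]
This is the dual form of \eqref{eq:Ustar}.

\textbf{Step 3: The scalar norms of $T$.} Suppose first that $1<p\le q<\infty$, and let
\[
R_j:=(M^P_j)^{1/p-1/2}(M^Q_j)^{1/2-1/q},\qquad0\le j\le d.
\]
Then $R_j=R(w)$, where $w_k=\frac12$ for $k>j$, while for $k\le j$ we take $w_k=\frac1p$ on $P$ and $w_k=\frac1q$ on $Q$. For this choice $(\frac1p,\frac1q,w)\in E_d(p,q)$. So it suffices to show that $\|T\|_{p,q}\lesssim\max_jR_j$.

If $2\le p\le q$, this follows from \eqref{eq:U} for $U_Q$, the inequality $N_{j,q}\le N_{j,p}$, and \eqref{eq:Ustar} for $U_P^*$. If $p\le q\le2$, apply the same argument to $T^*=U_PU_Q^*$ from $L^{q'}$ to $L^{p'}$; it produces the same numbers $R_j$. If $p\le2\le q$, note that \eqref{eq:U} gives $\|U_A\|_{\ell^2\to L^t}\lesssim(M^A_d)^{1/2-1/t}$ for $t\ge2$. Hence
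\[
\|T\|_{p,q}\le\|U_Q\|_{\ell^2\to L^q}\|U_P\|_{\ell^2\to L^{p'}}\lesssim R_d.
\]

Finally let $p=1$ or $q=\infty$. The kernel of $T$ is $\sum_bf^Q_b(\omega')f^P_b(\omega)$. Exactly one term of this sum is non-zero, because $\omega$ prescribes the steps in $P$ and $\omega'$ prescribes the steps in $Q$. Therefore
\[
\|T\|_{p,q}\le\|T\|_{1,\infty}=(M^P_dM^Q_d)^{1/2}=R(\ind_P).
\]
Since $(\frac1p,\frac1q,\ind_P)\in E_d(p,q)$, this completes the proof of \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quant}]
Put $s_k:=1/w_k$. The identity from $\ell^{\br}_{\bn}$ to $\ell^{\mathbf s}_{\bn}$ has distortion at most $\prod_kn_k^{|1/r_k-w_k|}$. So the upper bound follows from Lemma \ref{lem:positive}.

Let $\mathcal L$ be the convex set of functionals $\Lambda$ allowed in Proposition \ref{prop:game}. The coefficients $\lambda$ and $\mu$ are unrestricted, so $\sup_{\Lambda\in\mathcal L}\Lambda(z-\zeta)$ is infinite unless $\zeta=(\frac1p,\frac1q,w)$ for some $w$. In that case it equals $\sum_k|1/r_k-w_k|\log n_k$. As $C_d(K)$ is compact and convex, the minimax theorem gives
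\[
\log D=\inf_{\zeta\in C_d(K)}\sup_{\Lambda\in\mathcal L}\Lambda(z-\zeta)=\sup_{\Lambda\in\mathcal L}\min_{\zeta\in C_d(K)}\Lambda(z-\zeta).
\]
For each $\Lambda\in\mathcal L$, Proposition \ref{prop:game} provides an operator with
\[
\frac{[T]^{\bn}_z}{\|T\|_K}\gtrsim_{K,d}\exp\Big(\min_{\zeta\in C_d(K)}\Lambda(z-\zeta)\Big).
\]
Taking the supremum over $\Lambda$ gives the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Lemma \ref{lem:positive} shows that (ii) implies (i). If $z\notin C_d(K)$, then $z$ has positive $\ell^1$-distance $\eta$ from this compact set. For $\bn=(n,\dots,n)$ we get $D\ge n^\eta$. By Theorem \ref{thm:quant} and Lemma \ref{lem:reduction}, (i) fails.
\end{proof}

\subsection{Special cases}
Taking $K=\{(p,p)\}$ and using the description following \eqref{eq:delta}, we obtain the distance from any finite-dimensional mixed-norm space to the subspaces of quotients of $L^p$-spaces.

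\begin{cor}\label{cor:distance}
For $p\in(1,\infty)$, $\br\in[1,\infty]^d$, and $\bn\in\NN^d$,
\[
\kappa_p(\ell^{\br}_{\bn})\simeq_{p,d}\min\Big\{\prod_{k=1}^dn_k^{|1/r_k-1/s_k|}:p,s_1,\dots,s_d,2\text{ is monotone}\Big\}.
\]
In particular, if $p\le s<r\le2$ or $2\le r<s\le p$, then
\[
\kappa_p(\ell^r_n(\ell^s_m))\simeq_p\min\{n,m\}^{|1/r-1/s|}.
\]
\end{cor}

\begin{proof}
Only the second statement needs an argument. Every admissible pair $(s_1,s_2)$ is ordered oppositely to $(r,s)$, so $|\frac1r-\frac1{s_1}|+|\frac1s-\frac1{s_2}|\ge|\frac1r-\frac1s|$. This gives the lower bound. For the upper bound take $s_1=s_2\in\{r,s\}$.
\end{proof}

\begin{example}
Two further cases of Theorem \ref{thm:main} can be written down explicitly.
\begin{enumerate}[(i)]
\item Let $1<p_0<2<p_1<\infty$, and define $\delta_k$ by \eqref{eq:delta}. Every operator bounded on $L^{p_0}$ and $L^{p_1}$ is $\ell^{\br}$-bounded on $L^p$ if and only if
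\[
\frac{\sum_{k=0}^d\max\{\delta_k,0\}}{1/p_0-1/2}+\frac{\sum_{k=0}^d\max\{-\delta_k,0\}}{1/2-1/p_1}\le1.
\]
\item Let $1<p\le q<2$, $\alpha:=\frac1p-\frac12$, and $\beta:=\frac1q-\frac12$. Every bounded operator from $L^p$ to $L^q$ is $\ell^r(\ell^s)$-bounded if and only if
\[
r,s\in[p,2]\qquad\text{and}\qquad\beta\Big(\frac1s-\frac12\Big)\le\alpha\Big(\frac1r-\frac12\Big).
\]
Indeed, in the coordinates $(\frac1r-\frac12,\frac1s-\frac12)$ the convex hull is spanned by $(0,0)$, $(\alpha,0)$, $(\alpha,\alpha)$, and $(\beta,\alpha)$.
\end{enumerate}
\end{example}

\section{Fourier multipliers}\label{sec:mult}

The operators of Section \ref{sec:general} are not translation invariant, so Theorem \ref{thm:mult} requires another construction. We carry it out on finite abelian groups and then transfer it to $\RR$.

\subsection{Multipliers on finite groups}

\begin{prop}\label{prop:groups}
Let $d\ge1$ and $N\ge2$. There are convolution operators $T_n$, $n\in\NN$, on finite abelian groups such that
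\begin{equation}\label{eq:scalar}
\sup_n\|T_n\|_q\lesssim_{q,d}N^{|1/q-1/2|},\qquad q\in(1,\infty),
\end{equation}
and such that for all $r_0\in[1,\infty)$ and $\br\in[1,\infty)^d$,
\begin{equation}\label{eq:vector}
\sup_n\|T_n\|_{r_0;\ell^{\br}}\ge\prod_{k=1}^dN^{|1/r_{k-1}-1/r_k|}.
\end{equation}
\end{prop}

\begin{proof}
In Section \ref{subs:tree} take $\Omega_k=\ZZ_N$ with uniform probability and $I_k=\ZZ_N\times\{1,\dots,n\}$. Then $\Omega$ is a product of copies of $\ZZ_N$ and $\{-1,1\}$, so it is a finite abelian group. For a leaf $b=((i_1,l_1),\dots,(i_d,l_d))$ put
\[
(\tau\phi)_b(y_1,\dots,y_d):=\phi_b(y_1-i_1,\dots,y_d-i_d),
\]
and define $T_n:=U\tau U^*$. The range of $U$ is spanned by the characters $\eps_b\chi(x(b))$, where $\chi$ is a character of $\ZZ_N^d$. These are eigenfunctions of $T_n$, and $T_n$ annihilates all other characters. Thus $T_n$ is a convolution operator.

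\textbf{Proof of \eqref{eq:scalar}.} Since $\|T_n\|_q=\|T_n\|_{q'}$, we may assume $q\ge2$. By Lemma \ref{lem:tree} it suffices to show that
\begin{equation}\label{eq:tau}
\|\tau\phi\|_{(j,q)}\le N^{1/2-1/q}\|\phi\|_{(j,q)},\qquad1\le j\le d.
\end{equation}
Consider the term of $\|\tau\phi\|^q_{(j,q)}$ corresponding to $a\in B_{j-1}$. The translations in $y_{j+1},\dots,y_d$ disappear under $\EE_{>j}$. The translations in $y_1,\dots,y_{j-1}$ are the same for all $b\succeq a$, so they disappear under $\EE_{\le j}$. For $i\in\ZZ_N$ let $\psi_i$ be the sum of $\EE_{>j}|\phi_b|^2$ over the leaves $b\succeq a$ with $i_j=i$. The term in question then equals
\[
\EE_{\le j}\Big(\sum_{i\in\ZZ_N}\psi_i(y_1,\dots,y_{j-1},y_j-i)\Big)^{q/2}.
\]
By H\"older's inequality and translation invariance this is at most
\[
N^{q/2-1}\sum_i\EE_{\le j}\psi_i^{q/2}\le N^{q/2-1}\,\EE_{\le j}\Big(\sum_i\psi_i\Big)^{q/2}.
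\]
Summing over $a$ gives \eqref{eq:tau}.

\textbf{Proof of \eqref{eq:vector}.} For $\sigma\in\{-1,0,1\}^d$ define $f^\sigma=(f^\sigma_b)_{b\in B_d}$ by
\[
f^\sigma_b:=\eps_b\prod_{k=1}^d\ind_{\{x_{b|k-1}=\sigma_ki_k\}}.
\]
If $\sigma\in\{-1,0\}^d$, then $T_nf^\sigma=f^{\sigma+(1,\dots,1)}$. We claim that
\begin{equation}\label{eq:lln}
\lim_{n\to\infty}n^{-(1/r_1+\dots+1/r_d)}\|f^\sigma\|_{L^{r_0}(\ell^{\br})}=\prod_{k:\,\sigma_k=0}N^{1/r_k-1/r_{k-1}}.
\end{equation}
To deduce \eqref{eq:vector}, choose $\sigma_k=-1$ if $r_k\le r_{k-1}$ and $\sigma_k=0$ otherwise. Then apply \eqref{eq:lln} to $f^\sigma$ and to $T_nf^\sigma$.

To prove \eqref{eq:lln}, put $Z_b:=1$ for $b\in B_d$. For $a\in B_{k-1}$ define recursively
\[
Z_a:=\Big(\sum_{i\in\ZZ_N}\ind_{\{x_a=\sigma_ki\}}\,\frac1n\sum_{l=1}^nZ_{(a,(i,l))}^{r_k}\Big)^{1/r_k}.
\]
Then $\|f^\sigma\|_{\ell^{\br}}=n^{1/r_1+\dots+1/r_d}Z_\emptyset$ pointwise. For fixed $k$ the variables $Z_c$, $c\in B_k$, are independent, identically distributed, and bounded by $N^d$. Let $\rho_k$ be their common $L^{r_k}$-norm. Each average over $l$ has mean $\rho_k^{r_k}$ and variance $O(1/n)$. Therefore
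\[
Z_a-\rho_k\,\big|\{i\in\ZZ_N:\sigma_ki=x_a\}\big|^{1/r_k}
\]
is uniformly bounded and tends to zero in probability as $n\to\infty$.

If $\sigma_k=\pm1$, the cardinality in this expression is $1$, so $\rho_{k-1}=\rho_k+o(1)$. If $\sigma_k=0$, it equals $N\ind_{\{x_a=0\}}$, so $\rho_{k-1}=N^{1/r_k-1/r_{k-1}}\rho_k+o(1)$. Since $\rho_d=1$, this proves \eqref{eq:lln}.
\end{proof}

\subsection{Multipliers on the line}
The next lemma combines the Fej\'er kernel extension of multipliers \cite{Jod70} with the transference method \cite{CW76}.

\begin{lem}\label{lem:transfer}
Let $T$ be a convolution operator on a finite abelian group $G$. There is a finite linear combination $\widetilde T$ of translations of $\RR$ such that $\|\widetilde T\|_{p;X}=\|T\|_{p;X}$ for all $p\in[1,\infty)$ and all Banach spaces $X$.
\end{lem}

\begin{proof}
Write $G=\ZZ_{N_1}\times\dots\times\ZZ_{N_L}$ and $Tg(x)=\sum_{y\in G}k(x-y)g(y)$. Let $\pi\colon\ZZ^L\to G$ be the quotient map. It maps the box $R:=\prod_j\{0,\dots,N_j-1\}$ bijectively onto $G$. Fix an injective homomorphism $h\colon\ZZ^L\to\RR$, and define
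\[
\widetilde Tf(t):=\frac1{|R|}\sum_{x,y\in R}k(\pi(x-y))\,f(t-h(x-y)).
\]
With normalised measure on $G$, the maps
\[
Af(t,\pi x):=f(t+h(x))\quad(x\in R),\qquad BF(t):=\frac1{|R|}\sum_{x\in R}F(t-h(x),\pi x)
\]
are contractions between $L^p(\RR;X)$ and $L^p(\RR\times G;X)$. Since $\widetilde T=BTA$, we get $\|\widetilde T\|_{p;X}\le\|T\|_{p;X}$.

Conversely, let $g\colon G\to X$ and $W:=\{-M,\dots,M\}^L$. Choose $\eta>0$ so small that the intervals $J_u:=h(u)+[0,\eta)$, $u\in W$, are disjoint. Put $f:=\sum_{u\in W}\ind_{J_u}g(\pi u)$. Whenever $u+R-R\subset W$, we have $\widetilde Tf=Tg(\pi u)$ on $J_u$. As $M\to\infty$, the proportion of such $u$ in $W$ tends to $1$, and $\pi u$ becomes equidistributed in $G$. This gives the reverse inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mult}]
If $m\in M^q$, then $T_m$ is bounded on $L^q$ and $L^{q'}$. So the conditions in (i) and (ii) are sufficient, by Lemma \ref{lem:positive} and the description following \eqref{eq:delta}.

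For necessity, fix $p$ and $\br$ and put $\Phi(m):=\|T_m\|_{p;\ell^{\br}}$. Finite-dimensional Hilbert spaces embed almost isometrically into $\ell^{r_d}$. Consequently $\|T\|_{p;\ell^{(\br,2)}}\le\|T\|_{p;\ell^{\br}}$ for every operator $T$. Apply Proposition \ref{prop:groups} with depth $d+1$, $r_0=p$, and exponents $(\br,2)$, and then apply Lemma \ref{lem:transfer}. For each $N\ge2$ we obtain a symbol $m_N$ with
\begin{equation}\label{eq:mN}
\|m_N\|_{M^t}\lesssim_{t,d}N^{|1/t-1/2|}\quad(1<t<\infty),\qquad\Phi(m_N)\ge\tfrac12N^{V(p,\br)}.
\end{equation}

The functional $\Phi$ is a supremum of seminorms $m\mapsto|\langle T_mf,g\rangle|$, where $f$ and $g$ are simple functions with finitely many non-zero coordinates. These seminorms are continuous on $L^\infty(\RR)$, hence on $M^q$. If $V(p,\br)>\frac1q-\frac12$, then \eqref{eq:mN} shows that $\Phi$ is unbounded on the unit ball of $M^q$. By the Banach--Steinhaus theorem, $\Phi=\infty$ on a dense $G_\delta$-subset of $M^q$. This proves (i).

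Suppose that $\Phi$ is finite on the Fr\'echet space $\bigcap_{1<t\le2}M^t$, whose norms increase as $t\downarrow1$. By the same theorem, $\Phi\lesssim\|\cdot\|_{M^t}$ on this space for some $t\in(1,2]$. Now \eqref{eq:mN} gives $V(p,\br)\le\frac1t-\frac12<\frac12$, which proves (ii).

Finally let $q<2$. By Baire's theorem there is an $m\in M^q$ such that $\|T_m\|_{p;\ell^{\br}}=\infty$ for every $d$ and all rational $p,\br$ with $V(p,\br)>\frac1q-\frac12$. For each $d$, the set of points $(\frac1p,\frac1{r_1},\dots,\frac1{r_d})$ at which this norm is finite is convex. By (i) it contains a neighbourhood of $(\frac12,\dots,\frac12)$. If it contained a point with $V>\frac1q-\frac12$, it would contain a non-empty open set of such points, and hence a rational one. This contradicts the choice of $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kwapien}]
Lemma \ref{lem:positive} and Theorem \ref{thm:Kw} give (iv)$\Rightarrow$(i)$\Rightarrow$(ii), and (ii)$\Rightarrow$(iii) is immediate. If (iii) holds, then Theorem \ref{thm:mult} with $q=\min\{p,p'\}$ gives $V(p,\br)\le|\frac1p-\frac12|$. Thus equality holds in the triangle inequality for the increments \eqref{eq:delta}, which is (iv).
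\end{proof}

\begin{thebibliography}{99}

\bibitem{ALV}
A.~Amenta, E.~Lorist, and M.~Veraar.
Fourier multipliers in Banach function spaces with UMD concavifications.
{\em Trans. Amer. Math. Soc.}, 371(7):4837--4868, 2019.

\bibitem{BP61}
A.~Benedek and R.~Panzone.
The space $L^p$, with mixed norm.
{\em Duke Math. J.}, 28:301--324, 1961.

\bibitem{BL76}
J.~Bergh and J.~L\"ofstr\"om.
{\em Interpolation spaces. An introduction}.
Springer-Verlag, Berlin, 1976.

\bibitem{BRS81}
J.~Bourgain, H.~P. Rosenthal, and G.~Schechtman.
An ordinal $L^p$-index for Banach spaces, with application to complemented subspaces of $L^p$.
{\em Ann. of Math. (2)}, 114:193--228, 1981.

\bibitem{CW76}
R.~R. Coifman and G.~Weiss.
{\em Transference methods in analysis}.
CBMS Regional Conference Series 31, American Mathematical Society, 1976.

\bibitem{DLOT}
H.~G. Dales, N.~J. Laustsen, T.~Oikhberg, and V.~G. Troitsky.
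Multi-norms and Banach lattices.
{\em Dissertationes Math.}, 524:1--115, 2017.

\bibitem{FLM77}
T.~Figiel, J.~Lindenstrauss, and V.~D. Milman.
The dimension of almost spherical sections of convex bodies.
{\em Acta Math.}, 139:53--94, 1977.

\bibitem{Her71}
C.~Herz.
The theory of $p$-spaces with an application to convolution operators.
{\em Trans. Amer. Math. Soc.}, 154:69--82, 1971.

\bibitem{HR72}
C.~Herz and N.~Rivi\`ere.
Estimates for translation-invariant operators on spaces with mixed norms.
{\em Studia Math.}, 44:511--515, 1972.

\bibitem{Jod70}
M.~Jodeit.
Restrictions and extensions of Fourier multipliers.
{\em Studia Math.}, 34:215--226, 1970.

\bibitem{JJ78}
W.~B. Johnson and L.~Jones.
Every $L_p$ operator is an $L_2$ operator.
{\em Proc. Amer. Math. Soc.}, 72:309--312, 1978.

\bibitem{Kal85}
N.~J. Kalton.
Banach spaces embedding into $L_0$.
{\em Israel J. Math.}, 52:305--319, 1985.

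\bibitem{Kwa72}
S.~Kwapie\'n.
On operators factorizable through $L_p$ space.
{\em Bull. Soc. Math. France, M\'em.}, 31--32:215--225, 1972.

\bibitem{KS}
S.~Kwapie\'n and C.~Sch\"utt.
Some combinatorial and probabilistic inequalities and their application to Banach space theory, I and II.
{\em Studia Math.}, 82:91--106, 1985, and 95:141--154, 1989.

\bibitem{MZ39}
J.~Marcinkiewicz and A.~Zygmund.
Quelques in\'egalit\'es pour les op\'erations lin\'eaires.
{\em Fund. Math.}, 32:115--121, 1939.

\bibitem{Mau74}
B.~Maurey.
{\em Th\'eor\`emes de factorisation pour les op\'erateurs lin\'eaires \`a valeurs dans les espaces $L^p$}.
Ast\'erisque 11, 1974.

\bibitem{McC74}
C.~McCarthy.
A multiplier counter-example for mixed-norm spaces.
{\em Studia Math.}, 49:209--216, 1974.

\bibitem{Rev26}
{\em Metric reverse Kwapie\'n--Sch\"utt inequalities}.
Preprint, arXiv:2612.16899, 2026.

\bibitem{Pis10}
G.~Pisier.
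Complex interpolation between Hilbert, Banach and operator spaces.
{\em Mem. Amer. Math. Soc.}, 208(978), 2010.

\bibitem{Qiu12}
Y.~Qiu.
On the UMD constants for a class of iterated $L_p(L_q)$ spaces.
{\em J. Funct. Anal.}, 263:2409--2429, 2012.

\bibitem{Ros70}
H.~P. Rosenthal.
On the subspaces of $L^p$ $(p>2)$ spanned by sequences of independent random variables.
{\em Israel J. Math.}, 8:273--303, 1970.

\end{thebibliography}

\end{document}
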